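\documentclass{amsart}
\usepackage{amssymb,latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Tt}{\mathcal{T}}

\begin{document}

\title[Rational curves of degree at most $21$ on a general quintic]
{Finiteness of rational curves of degree at most $21$ \\ on a general quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the finiteness part of Clemens' conjecture up to degree $21$: \emph{on a general quintic threefold the rational curves of degree at most $21$, smooth or singular, are finite in number.}
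\end{abstract}

\maketitle

\section{Introduction}

According to Clemens' conjecture (\cite{c}), a general quintic threefold carries finitely many rational curves of each degree. We prove this in the following range.

\begin{theorem}\label{main}
If $d\le 21$, then a general quintic threefold in $\PP^4$ contains only finitely many rational curves of degree $d$.
\end{theorem}

Here a rational curve is an integral curve of geometric genus $0$, possibly singular. For smooth curves, finiteness is due to Katz \cite{k} ($d\le 7$), Nijsse \cite{n} and Johnsen--Kleiman \cite{jk} ($d=8,9$), Cotterill \cite{c1} ($d=10$), Cotterill \cite{c2} and D'Almeida \cite{da} ($d=11$), and Ballico--Fontanari \cite{bf} ($d=12$). Singular curves of degree $d\le 11$ are covered by \cite{jk}, \cite{c1} and \cite{c2}. A conditional approach to smooth curves of degree $d\le 24$ is developed in \cite{jk2}. The preprint \cite{w} announces the conjecture in every degree; we make no use of it.

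Let $M_d$ be the variety of morphisms $\PP^1\to\PP^4$ of degree $d$ which are birational onto their image, taken up to reparametrization. Sheaves on a rational curve $C$ are always taken on its normalization, normal sheaves are taken modulo torsion, and twists refer to $\Oo_{\PP^4}(1)$. We write $h_C$ for the Hilbert function of $C\subset\PP^4$ and set $R_t:=H^0(\Oo_{\PP^4}(t))$ and $V:=R_1$.

Suppose that Theorem \ref{main} fails and let $d$ be the first degree in which it does. Thus $12\le d\le 21$. Some component of the incidence variety $\{(C,F)\in M_d\times R_5: F_{|C}=0\}$ dominates $R_5$ with fibers of positive dimension. A dense open subset $Z$ of this component is a vector bundle over a smooth irreducible locally closed set $M\subset M_d$ on which $h_C$ is constant. Since $\dim Z\ge 127$, we have
\begin{equation}\label{one}
\dim M\ge h_C(5)+1 .
\end{equation}

For non-degenerate curves we first deduce from (\ref{one}) that $C$ lies on no quartic (Lemma \ref{quartic}). This is not yet a contradiction, because a rational curve of degree $d\ge 18$ need not lie on a quartic. To go further we deform the quintic $X$ while keeping a hyperplane section $Y$ fixed, and we follow the points of $C\cap Y$ by means of Mumford's two-forms on the symmetric product of $Y$ (\cite{mu}). These forms are constant along the family of curves on $X$ (Lemma \ref{constant}). In the same spirit, Voisin \cite{v} computes the infinitesimal invariant of a normal function from hyperplane sections. Let $S\subset X$ be the surface swept out by the curves. The main step is Lemma \ref{tangent}, which says that deformations fixing the $d$ points $C\cap Y$ must fix the whole curve $S\cap Y$. In Lemma \ref{last} a degree computation on $\overline{M}_{0,11}$ shows that there are too many such deformations. In Section \ref{deg} we exclude degenerate rational curves of any degree $d\ge 6$.

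Our argument stops at $d=21$ (see Remark \ref{limit}), so it falls short of the full conjecture. It also does not show that the curves in Theorem \ref{main} are smooth, disjoint, or infinitesimally rigid.

The ground field is $\CC$. Since $d$ is fixed, it is enough to argue with very general quintics.

\section{Non-degenerate case}\label{non}

We begin by choosing the component $Z$ conveniently.

\begin{lemma}\label{pencil}
If a surface $S\subset\PP^4$ is swept out by rational curves of degree $d$, then a resolution $S'$ of $S$ is swept out by smooth rational curves of degree at most $d$.
\end{lemma}

\begin{proof}
If $S'$ is not rational, the curves are the fibers of its Albanese map. Assume that $S'$ is rational. Let $H$ be the hyperplane class and let $a$ be the least real number such that $K+aH$ is pseudo-effective. A general curve $C$ of the family is nef and has $-K\cdot C\ge 2$, so $ad\ge 2$. Contract successively the $(-1)$-curves on which the image of $K+aH$ is non-positive. By the cone theorem we reach either a $\PP^1$-bundle with $K+aH$ trivial on the fibers, or $\PP^2$ with $K+aH\equiv 0$.

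In the first case the fibers have degree $2/a\le d$. In the second case write $aH=3L-\sum m_iE_i$ and $C=nL-\sum \mu_iE_i$, where $0\le m_i\le 1$, $\mu_i\ge 0$ and $\sum\mu_i\le 3n-2$. Let $m$ be the largest $m_i$ (or $0$ if there is none). As $H$ is nef, $m$ is attained at a point of $\PP^2$. The lines through this point have degree $(3-m)/a$, while $ad\ge 3n-m(3n-2)\ge 3-m$.
\end{proof}

Let $(C,F)\in Z$ be general and set $X:=\{F=0\}$. By the \emph{family of $C$} we mean the component containing $C$ of the fiber of $Z$ over $F$. Since $X$ is not uniruled, this family sweeps out a surface $S$. By Lemma \ref{pencil} and the minimality of $d$, we may choose $Z$ so that $C$ is smooth on a resolution of $S$. In this section we assume that $C$ spans $\PP^4$.

Let $H$ be a general hyperplane and $\Gamma:=C\cap H$. We recall the uniform position principle (\cite{he}): as $H$ varies, the monodromy acts on $\Gamma$ as the full symmetric group. Call a subspace $G\subseteq\CC^\Gamma$ \emph{uniform} if any $\dim G$ coordinates are independent on $G$. The same definition applies to a direct sum of lines indexed by $\Gamma$. Every subspace which depends algebraically on $H$, and not on an ordering of $\Gamma$, is uniform. The coordinatewise product of two non-zero uniform subspaces satisfies Castelnuovo's inequality
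\begin{equation}\label{cast}
\dim (G\cdot G')\ge \min\{d,\ \dim G+\dim G'-1\}.
\end{equation}
Indeed, in a subset of this cardinality each point is separated from the others by a product $gg'$.

\begin{lemma}\label{gamma}
We have $h_\Gamma(5)=d-\epsilon$ with $\epsilon\in\{0,1\}$. If $\epsilon=1$, then $d=20$ and $\Gamma$ lies on an integral complete intersection of two quadric surfaces.
\end{lemma}

\begin{proof}
If $h_\Gamma(2)=10$, then (\ref{cast}) gives $h_\Gamma(5)=d$. If $h_\Gamma(2)=9$, it gives the same for $d\le 20$. For $d=21$ it gives $h_\Gamma(3)\ge 12$ and $h_\Gamma(4)\ge 17$. By Macaulay's bound, $h_\Gamma(3)=12$ would force $h_\Gamma(4)\le 15$. Hence $h_\Gamma(3)\ge 13$ and $h_\Gamma(5)\ge 9+13-1=21$.

In the other cases we use that the general quintic surface $X\cap H$ contains no curve of degree $3$ or $4$, by the Noether--Lefschetz theorem. If $h_\Gamma(2)=7$, then $\Gamma$ lies on a twisted cubic by Castelnuovo's lemma. So $d\le 15$, and (\ref{cast}) gives $h_\Gamma(5)=d$.

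If $h_\Gamma(2)=8$, then $\Gamma$ lies on a complete intersection $D$ of two quadrics. A line, a plane curve and a twisted cubic contain at most $2$, $3$ and $7$ points of $\Gamma$ respectively, so $D$ is integral. Hence $d\le 20$. Since $p_a(D)=1$, we have $h^1(\Ii_{\Gamma,D}(5))=0$ if $d<20$ and $h^1(\Ii_{\Gamma,D}(5))\le 1$ if $d=20$.
\end{proof}

Note that $d+\epsilon\le 21$. Since $h_C(t)\ge h_C(t-1)+h_\Gamma(t)$, from (\ref{one}) we get
\begin{equation}\label{two}
\dim M\ge h_C(4)+d+1-\epsilon .
\end{equation}

\begin{lemma}\label{families}
Let $Q\subset\PP^4$ be an integral hypersurface of degree $t\in\{2,3,4\}$. Assume that $Q$ contains an irreducible family, of dimension $s>d$, of non-degenerate rational curves of degree $d$.

\quad (a) If the curves sweep out a surface $\Sigma$, then either $\Sigma$ is a projection of a rational normal scroll of degree $e\ge 3$ and $s\le 2d+1-e$, or $\Sigma$ is a projection of the Veronese surface and $s\le 3d/2-1$. In both cases $s\le 2d-2$.

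\quad (b) We have $s\le 3d$. The hypersurfaces $Q$ for which $s>2d$ can occur depend on at most $5t+4$ parameters.

\quad (c) If $t=4$ and a general hyperplane section of $Q$ has at most rational double points, then the curves sweep out a surface.
\end{lemma}

\begin{proof}
In this proof $C$ denotes a general curve of the given family.

(a) A resolution of $\Sigma$ is rational, and on it $s\le -K\cdot C-1$. Hence $(K+H)\cdot C<0$ and $h^0(K+H)=0$. So the hyperplane sections are rational and $|H|$ maps the resolution onto a surface of minimal degree. On a scroll of degree $e$ with ruling $f$ we have $K+2H\equiv(e-2)f$ and $C\cdot f\ge 1$. On the Veronese surface $-K\cdot C=3d/2$. The bounds follow.

(b) By (a) we may assume that the curves cover $Q$. On a resolution $Q'$ the curve $C$ is free and $s\le -K\cdot C$. Let $Y'\supset D$ be general surface and curve sections of $Q'$. By Kawamata--Viehweg vanishing, $H^0(K+3H)$ surjects onto $H^0(K_D+H)\ne 0$. Hence $s\le 3d$.

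Assume $s>2d$. Then $h^0(K+2H)=0$, and vanishing gives $h^0(K_{Y'}+H)=0$. Moreover $Q'$ is regular: otherwise a fiber of its Albanese map would contain a family of dimension $s-1\ge 2d$, against (a). Thus $Y'$ is regular, $D$ is rational and $h^0(Q',H)=t+3$. So $Q$ is a projection of a threefold of minimal degree in $\PP^{t+2}$. There are finitely many of these up to projective equivalence, and each has a projective automorphism group of dimension at least $10$. Therefore $Q$ depends on at most $5(t+3)-1-10$ parameters.

(c) Assume that the curves cover $Q$ and keep the notation of (b). We have $h^0(K_{Y'})=1$, while $h^0(K+H)=0$ because $s>d$. Hence $h^1(K)\ne 0$, that is, $Q'$ has a non-zero holomorphic two-form. On the other hand the curves through a general point move, so the spanned bundle $T_{Q'|C}$ has at least two positive summands. Then every two-form vanishes along $C$, a contradiction.
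\end{proof}

\begin{lemma}\label{duval}
The integral quartic threefolds whose general hyperplane section has a singularity other than a rational double point form a set of codimension at least $21$ in $|\Oo_{\PP^4}(4)|$.
\end{lemma}

\begin{proof}
Let $Q$ be general in a component of this set and let $G\in R_4$ be tangent to the component at $Q$. Then $G$ vanishes on $\mathrm{Sing}(Q)$. The quartics singular along a plane have codimension $35-6=29$, and any other surface imposes at least $25$ conditions on $G$. So we may assume that $Q$ is normal and that the bad singularities lie along a curve $\Xi$.

Take affine coordinates $x,y_1,y_2,y_3$ centered at a general point of $\Xi$, with $x$ general. On each slice $\{x=\mathrm{const}\}$ let $\mathfrak m$ be the ideal of the singular point and $J$ the Jacobian ideal. If the multiplicity is at least $3$, set $\mathfrak e:=\mathfrak m^3+J$. Otherwise the singularity is a double point which is not of type $A_n$ or $D_n$. Its equation is then $w_1^2$ or $w_1^2+w_2^3$ modulo $\mathfrak m^4$, in coordinates depending holomorphically on $x$ and on $Q$, and we set $\mathfrak e:=\mathfrak m^4+J$. In both cases, differentiating the equation shows that $G\in\mathfrak e$ on each slice.

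For $j=0,\dots,4$ the colength of $\mathfrak e+\mathfrak m^{j+1}$ is at least $1,4,7,7,7$ in the first case and at least $1,3,5,6,6$ in the second. This bounds from below the rank of the polynomials of degree $\le j$ in $\Oo/\mathfrak e$. The quotients $\Oo/\mathfrak e$ form a free $\CC\{x\}$-module. Filtering $R_4$ by the powers of $x$, we see that its image in this module has dimension at least $1+3+5+6+6=21$.
\end{proof}

\begin{lemma}\label{quartic}
The curve $C$ lies on no quartic hypersurface.
\end{lemma}

\begin{proof}
Assume the contrary. If $C$ lies on no cubic, then all quartics through $C$ are integral. Otherwise they include the multiples of an integral hypersurface of degree $2$ or $3$. By Bertini's theorem, either the general quartic through $C$ is integral, or all of them are multiples of one cubic or of one quadric.

\quad (a) Suppose that they are multiples of a cubic. Then $h_C(4)=65$ and (\ref{two}) gives $\dim M\ge 65+d$. Lemma \ref{families} gives $\dim M\le\max\{34+2d,19+3d\}$, which is smaller.

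\quad (b) Suppose that they are multiples of a quadric. Then $h_C(4)=55$, so $56+d-\epsilon\le \dim M\le 14+3d$. This forces $d=21$ and $\dim M=77$. The space of genus $0$ stable maps of given degree to a smooth quadric threefold $Q$ is irreducible (\cite{kp}), so $C$ is a general rational curve of degree $21$ on $Q$. By (\ref{one}) we have $h_C(5)\le 76$.

Through $19$ general points of $Q\cap H$ passes a chain of $19$ lines of $Q$. Hence a general rational curve $C'\subset Q$ of degree $19$ meets $H$ in general points of $Q\cap H$, and $h_{C'}(4)\ge 1+4+9+16+19=49$. Let $D\subset Q\cap H$ be a general conic through one of these points. The union of $D$ and the other points imposes $11+18$ conditions on quintics. So $h_{C'\cup D}(5)\ge 49+29=78$, and semicontinuity gives a contradiction.

\quad (c) Suppose that a general quartic $Q\supset C$ is integral. By (\ref{two}) the pairs $(C,Q)$ form a family of dimension at least $70+d-\epsilon$. Let $i$ be the codimension of its image in $|\Oo_{\PP^4}(4)|$. On $Q$ the curve $C$ moves in a family of dimension
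$$s\ge d+1-\epsilon+i .$$
If $\epsilon=1$, then $Q\cap H$ contains the curve of degree $4$ given by Lemma \ref{gamma}, so $i\ge 1$ by the Noether--Lefschetz theorem. Thus $s>d$ in any case.

If $i\ge 21$, then $s>2d$. By Lemma \ref{families} the pairs would then depend on at most $24+3d<70+d-\epsilon$ parameters. Hence $i\le 20$. By Lemmas \ref{duval} and \ref{families}, $Q\cap H$ has at most rational double points and the curves sweep out a surface $\Sigma\subset Q$ as in Lemma \ref{families}(a).

If $\Sigma$ is a cubic scroll, then $d\le 15$ because $\Sigma\not\subset X$, and $\dim M\le 18+2d-2$. If $\Sigma$ is a projected Veronese surface, then $\dim M\le 21+3d/2-1$. Both bounds contradict (\ref{two}), since $h_C(4)\ge 1+4+7+10+12=34$.

So $\Sigma$ is a scroll of degree $e\ge 4$, and $e\le 2d+1-s\le 21-i$. The pairs $(\Sigma,Q)$ depend on at least $69-i$ parameters. We count them again after fixing $H$. The surface $Q\cap H$ depends on at most $34$ parameters, and it is not uniruled, so the rational curve $\Theta:=\Sigma\cap H$ does not move on it. Given $\Theta$, the rulings of $\Sigma$ define a splitting of $T_{\PP^4}(-1)_{|\Theta}\to N_{H}(-1)_{|\Theta}=\Oo_\Theta$. Such splittings depend on $h^0(T_H(-1)_{|\Theta})=e+3$ parameters. Given $\Sigma$ and $Q\cap H$, the quartic $Q$ depends on $h^0(\Ii_\Sigma(3))$ parameters. Hence
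$$h^0(\Ii_\Sigma(3))\ge 69-i-34-(e+3)\ge 11 .$$
But a general plane section of $\Sigma$ has Hilbert function at least $1,3,4,4$ in degrees $0,\dots,3$. So $h_\Sigma(3)\ge 1+4+8+12=25$ and $h^0(\Ii_\Sigma(3))\le 10$, a contradiction.
\end{proof}

We now turn to the two-forms. By generic smoothness, $Z\to R_5$ is smooth along the fiber over $F$. A tangent vector to $Z$ at $(C,F)$ gives a pair $(G,v)\in R_5\times H^0(N_C)$ with $dF(v)=-G_{|C}$, and every $G$ occurs. Choose such a section $v=v_G$ linearly in $G$. The sequence
$$0\to N_{C,X}\to N_C\xrightarrow{dF}\Oo_C(5)\to 0$$
yields a coboundary map $\psi:R_4\to H^1(N_{C,X}(-1))$. The residue three-form $\Omega_X$ of $F$ defines a skew pairing $\wedge$ on $N_{C,X}$ with values in $\omega_C$, hence a pairing $\langle\ ,\ \rangle$ between $H^0(N_{C,X}(1))$ and $H^1(N_{C,X}(-1))$. Set
$$E:=\{\mu\in H^0(N_{C,X}(1)):\ \langle\mu,\psi(P)\rangle=0 \text{ for all }P\in R_4\}.$$
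For $y\in V$ the class $y\psi(P)\in H^1(N_{C,X})$ is zero, since $yP$ lifts to $H^0(N_C)$. Therefore
\begin{equation}\label{sigma}
V\cdot H^0(N_{C,X})\subseteq E .
\end{equation}
For $P\in R_4$ and $y,z\in V$ put $u_P(y,z):=z\,v_{yP}-y\,v_{zP}\in H^0(N_{C,X}(1))$. By (\ref{sigma}), the subspace
$$\Kk:=\{P\in R_4:\ u_P(y,z)\in E\text{ for all }y,z\in V\}$$
does not depend on the choice of the sections $v_G$.

Write $H=\{x=0\}$ and $Y:=X\cap H$. Let $Z_Y\subset Z$ be the preimage of the affine space $F+xR_4$. It has dimension at least $71$, and intersection with $H$ defines a map $\gamma$ from a neighborhood of $(C,F)$ in $Z_Y$ to $\Sym^dY$. If $(xP,v)$ is tangent to $Z_Y$, then $v(p)\in N_{C,X|p}=T_pY$ is the velocity of the point $p\in\Gamma$. The section $-v/x$ lifts $P$ outside $\Gamma$. So, after fixing signs,
\begin{equation}\label{res}
\langle\mu,\psi(P)\rangle=\sum_{p\in\Gamma}\Res_p\frac{\mu\wedge v}{x}.
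\end{equation}
For $y\in V$ let $\omega_y$ be the residue of $y\,\Omega_X/x$ along $Y$. It is a holomorphic two-form which is the same at all points of $Z_Y$, and $\Res_p(y\,v\wedge v'/x)=\omega_y(v(p),v'(p))$. We also write $\omega_y$ for the sum of these forms on $T:=\bigoplus_{p\in\Gamma}T_pY$.

\begin{lemma}\label{constant}
The space $\Kk$ is the same for all curves in the family of $C$. It contains every $P$ for which there is a tangent vector $(xP,v)$ with $v_{|\Gamma}=0$.
\end{lemma}

\begin{proof}
The restriction of $u_P(x,y)$ to $\Gamma$ is $y\,v_{xP}$, so (\ref{res}) gives
\begin{equation}\label{skew}
\langle u_P(x,y),\psi(P')\rangle=\omega_y(v_{xP|\Gamma},\,v_{xP'|\Gamma}).
\end{equation}
The right hand side is the value of the closed two-form $\gamma^*\omega_y$ on two tangent vectors of $Z_Y$. By (\ref{sigma}) and (\ref{res}), the kernel of this form contains the vectors tangent to the fibers of the submersion $Z_Y\to F+xR_4$. Being closed, the form is locally pulled back from $F+xR_4$. So (\ref{skew}) is constant on the family of $C$. This holds for general $x$, hence for all $x$ by linearity, and the first claim follows.

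By (\ref{skew}), the expression $\langle u_P(y,z),\psi(P')\rangle$ is skew in $P,P'$. Thus $\ker\psi\subseteq\Kk$. If $v_{|\Gamma}=0$, then $-v/x$ is a global lift of $P$, so $\psi(P)=0$.
\end{proof}

Let $\Aa\subseteq T$ be the image of $d\gamma$ and let $k$ be its codimension. Let $\Ff$ be the component through $(C,F)$ of the fiber of $\gamma$. Since $(C,F,H)$ is general, $\Aa$ is the tangent space at $\Gamma$ to the image of $\gamma$. So it is the same at all general points of $\Ff$, and so is
$$\Nn:=\{\tau\in\Aa:\ \omega_y(\tau,\Aa)=0\text{ for all }y\in V\}.$$
By (\ref{res}), every $\mu\in E$ defines a linear form on $T$ which vanishes on $\Aa$. Hence $\Nn$ contains
$$\Tt:=\{v_{|\Gamma}:\ (xP,v)\text{ is tangent to }Z_Y\text{ and }P\in\Kk\}.$$
Finally set $\Theta:=S\cap H$ and $\Nn_0:=\Nn\cap\bigoplus_{p\in\Gamma}T_p\Theta$. A general displacement of $C$ in its family gives a vector $\sigma\in\Tt\cap\Nn_0$ which is non-zero at every point of $\Gamma$.

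\begin{lemma}\label{numbers}
We have $71-2d+k\le\dim\Ff\le 2d+1$, so that $k\le 4d-70$. Moreover $\dim\Nn\le k-3$, and $\dim\Nn\le k-6$ if $\Nn\ne\Nn_0$. In particular $d\ge 19$.
\end{lemma}

\begin{proof}
The lower bound on $\dim\Ff$ follows from $\dim Z_Y\ge 71$. Choose vectors $q_1,\dots,q_d\in\CC^4$ representing the points of $\Gamma$. In the affine space $\PP^4\setminus H$, a curve of $M_d$ through $\Gamma$ has the form
\begin{equation}\label{xi}
\xi(t)=\xi_0+\sum_{i=1}^d\frac{r_iq_i}{t-t_i}.
\end{equation}
So these curves form an open subset of a vector bundle of rank $d+4$ over $M_{0,d}$, which has dimension $2d+1$. By Lemma \ref{quartic}, a point of $\Ff$ is determined by its curve. This gives the upper bound.

The linear forms $\omega_y(\tau,\cdot)$ with $\tau\in\Nn$ vanish on $\Aa$, so $k\ge\dim(V\cdot\Nn)$. The subspaces $\Nn_0\ne 0$ and $\Nn/\Nn_0\subseteq\bigoplus T_pY/T_p\Theta$ are uniform. We have $\dim(V\cdot\Nn)\ge\dim(V\cdot\Nn_0)+\dim(V\cdot(\Nn/\Nn_0))$. Since $k<d$, by (\ref{cast}) multiplication by $V$ raises the dimension of each non-zero piece by at least $3$. In particular $4\le k\le 4d-70$.
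\end{proof}

The next lemma adapts an argument of Arbarello and Cornalba on equisingular deformations of maps (\cite{ac}).

\begin{lemma}\label{zeros}
Let $\rho_1,\dots,\rho_d\in\CC^4$ be pairwise linearly independent vectors with sum zero. The points of $M_{0,d}$ at which $\eta:=\sum_i\rho_i\,dt/(t-t_i)$ has exactly $m$ zeros, counted with multiplicity, form a set of dimension at most $d-3-m$.
\end{lemma}

\begin{proof}
Let $D$ be the divisor of zeros of $\eta$. It has degree $m\le d-3$. As $h$ ranges over $H^0(T_{\PP^1}(D))$, the vectors $\dot t_i=-h(t_i)$ span a subspace of dimension $m$ of the tangent space of $M_{0,d}$. If the lemma fails, our set contains a non-constant analytic arc which is everywhere tangent to these subspaces. Along the arc, $\dot\eta$ is the differential of $-\sum\rho_i\dot t_i/(t-t_i)$. This function has the same polar parts as the contraction $h\eta$. Hence $\dot\eta=d(h\eta)$ is the Lie derivative of $\eta$ along $h$.

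Let $\vartheta$ be a non-constant ratio of two components of $\eta$. Then the derivative along the arc of the map $\phi:=(\vartheta,\eta/d\vartheta)$ equals $h(\phi)$, so the image of $\phi$ is constant. The map $\phi$ is birational onto its image. Indeed $\eta$ is a pull-back under $\phi$, so poles lying in the same fiber would have proportional residues. Thus all the $d>2$ poles are points of total ramification, which forces degree one. It follows that the pair $(\PP^1,\eta)$ is constant up to isomorphism along the arc, a contradiction.
\end{proof}

\begin{lemma}\label{tangent}
We have $\Tt\subseteq\Nn_0$.
\end{lemma}

\begin{proof}
Assume the contrary. By uniform position, a general $\tau\in\Tt$ is then transversal to $\Theta$ at every point of $\Gamma$, and $\dim\Nn\le k-6$ by Lemma \ref{numbers}.

Consider the triples consisting of a point of $\Ff$, a velocity $\sigma$ of $\Gamma$ along the family of the corresponding curve, and a vector $\tau$ in the corresponding space $\Tt$. They depend on at least $\dim\Ff+1+\dim\Tt$ parameters. We claim that $\sigma\in\Nn$ varies in a set of dimension at most $\dim\Tt$.

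To see this, take a two-parameter family $(C_{s,b},F_s)$ in $Z_Y$ with $(C_{s,0},F_s)\in\Ff$, and let $\Gamma(s,b)$ be its image under $\gamma$. By Lemma \ref{constant}, $\partial_sF_s=xP$ with $P\in\Kk$. So $\partial_s\Gamma(0,b)$ lies in the space $\Tt$ attached to $C_{0,b}$, and it vanishes at $b=0$. Its derivative at $b=0$ therefore lies in $\Tt$. This derivative is $\partial_s\sigma$, and the claim follows.

Hence the map sending a triple to $(\sigma,\tau)\in\Nn\times\Nn$ has rank at most $\dim\Tt+\dim\Nn$. Through a general triple we obtain an irreducible set $\Ff'\subseteq\Ff$ on which $\sigma$ and $\tau$ are fixed, with
\begin{equation}\label{big}
\dim\Ff'\ge\dim\Ff+1-\dim\Nn\ge 78-2d .
\end{equation}

Let $\Lambda\subseteq\CC^\Gamma$ be the space of vectors $(\theta_p(\sigma_p))_{p\in\Gamma}$, where $\theta=(\theta_p)$ ranges over the annihilator of $\Aa$. It is constant on $\Ff'$. The forms $\omega_y(\sigma,\cdot)$ span a space of dimension $4$ and map to zero, so $\dim\Lambda\le k-4\le 4d-74$.

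At a general point of $\Ff'$, write $\tau=v_{xP|\Gamma}$ with $P\in\Kk$, and denote also by $\sigma$ a section of $N_{C,X}$ with the given values on $\Gamma$. For $\mu\in E$, the differential $\mu\wedge\sigma/x$ has at most simple poles along $\Gamma$, and its vector of residues lies in $\Lambda$. Set $\eta_y:=u_P(x,y)\wedge\sigma/x$. Its residues are $\omega_y(\tau_p,\sigma_p)$. So the $\eta_y$ are the components of
$$\eta=\sum_i\frac{c_iq_i\,dt}{t-t_i},$$
where the numbers $c_i$ are non-zero and \emph{constant on $\Ff'$}. With the notation (\ref{xi}) we have $\xi_y=y/x$, and the identity $x\,u_P(y,z)=y\,u_P(x,z)-z\,u_P(x,y)$ gives
$$u_P(y,z)\wedge\sigma/x=\xi_y\eta_z-\xi_z\eta_y .$$
As $P\in\Kk$, the residues of this differential lie in $\Lambda$.

Let $m$ be the number of zeros of $\eta$ at a general point of $\Ff'$. By (\ref{big}) and Lemma \ref{zeros}, a general fiber of $\Ff'\to M_{0,d}$ over its image has dimension at least $81-3d+m$. On such a fiber $\eta$ is fixed and $\xi$ varies in a vector space of dimension $d+4$. Take $y,z$ general, so that $\eta_y$ and $\eta_z$ have exactly $m$ common zeros, and consider the linear map $\xi\mapsto\xi_y\eta_z-\xi_z\eta_y$.

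If $\xi$ is in its kernel, then $(\xi_y,\xi_z)=h\cdot(\eta_y,\eta_z)$ for a vector field $h$ whose poles are bounded by these $m$ zeros. Such fields form a space of dimension $m+3$, and $(\xi_y,\xi_z)$ determines $\xi$ up to two constants. So the kernel has dimension at most $m+5$. A differential with simple poles on $\PP^1$ is determined by its residues, hence
\begin{equation}\label{key}
76-3d\le\dim\Lambda\le 4d-74 .
\end{equation}
This is impossible for $d\le 21$.
\end{proof}

\begin{lemma}\label{last}
The general curve of $M$ cannot be non-degenerate.
\end{lemma}

\begin{proof}
We keep the above notation. Let $C'$ be a general curve in the family of $C$, chosen before $H$, and set $\Gamma':=C'\cap H$.

\quad (a) We first construct a large family of ruled surfaces with a common hyperplane section. Let $(C,F)$ move in $\Ff$ and let $C'$ move in the family of $C$. By Lemma \ref{constant}, the velocity of $\Gamma'$ lies in the space $\Tt$ attached to $C'$. This has two consequences. By Lemma \ref{tangent}, the points of $\Gamma'$ move tangentially to $\Theta$, so the integral curve $\Theta$ is constant on $\Ff$. By Lemma \ref{numbers}, $\Gamma'$ depends on at most $k-3$ parameters. Since $\Gamma'$ already moves when $F$ is fixed, fixing it leaves an irreducible set $\Gg\subseteq\Ff$ with
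$$\dim\Gg\ge\dim\Ff+1-(k-3)\ge 75-2d .$$

Recall that $C$ is smooth on a resolution of $S$. If its self-intersection there is zero, its family is a fibration over a curve $B$. Otherwise the family is open in a linear system, and we let $B\cong\PP^1$ be the pencil spanned by $C$ and $C'$. In both cases we get a map $\pi:\widetilde\Theta\to B$ of degree $d$ from the normalization of $\Theta$, having $\Gamma$ and $\Gamma'$ as fibers.

This map is constant on $\Gg$, up to isomorphism of the target. Indeed, a curve has only countably many maps of degree $d$ onto curves of positive genus up to isomorphism, and a map to $\PP^1$ is determined by two fibers. Replace $\Gg$ by an \'etale cover of an open subset if necessary. We then have curves $C_{u,b}\in M_d$, depending rationally on $(u,b)\in\Gg\times B$, with $C_{u,b}\cap H=\pi^{-1}(b)$.

\quad (b) The set $\Gg$ has codimension at most $4d-74\le d-11$ in the space (\ref{xi}) of all curves through $\Gamma$, and this space is smooth over $M_{0,d}$. So there is a subset $J\subset\Gamma$ with $11$ elements such that the map $\Gg\to M_{0,J}\cong M_{0,11}$ has surjective differential. Letting $H$ vary, uniform position shows that this holds for every $J$ with $11$ elements.

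\quad (c) Fix a general $u\in\Gg$; then $H$ is general with respect to the curves $C_{u,b}$. After a finite base change $B'\to B$, these curves extend to a family of stable maps. Resolving its total space, we get a smooth surface $S'\to B'$ with reduced nodal fibers, on which the pull-back of $H$ is a sum of sections $p_1,\dots,p_d$. These sections meet each other only in smooth fibers corresponding to points of $M_d$. Set
$$c:=\sum_{i<j}p_i\cdot p_j,\qquad c_J:=\sum_{i<j,\ i,j\in J}p_i\cdot p_j .$$
Let $\nu_J$ be the number of nodes of fibers having at least two sections indexed by $J$ on each side. We claim that
\begin{equation}\label{cj}
4c_J\le\nu_J\quad\text{for every }J\text{ with }11\text{ elements}.
\end{equation}

Consider on $M_{0,J}$ the pluricanonical form
$$\Omega:=\Big(\bigwedge_{i\in J}dt_i\,\big/\,\mathrm{vol}(SL_2)\Big)^{\otimes 10}\prod_{i<j}(t_i-t_j)^{-2}.$$
Along a boundary divisor of type $(s,11-s)$ it has order $10(s-2)-s(s-1)=s(11-s)-20\ge -2$; this is the formula for the canonical class in \cite{p}. Since $u$ is general, the rational map $\Gg\times B'\dashrightarrow\overline M_{0,J}$ is a morphism along $\{u\}\times B'$. By (b) we can choose tangent vectors $\partial_1,\dots,\partial_8$ to $\Gg$ at $u$ such that $\Phi:=\Omega(\partial_1,\dots,\partial_8)$ is a non-zero rational function on $B'$. Over the points where the sections are disjoint, $\Phi$ has at most $2\nu_J$ poles in total.

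Now let $b$ be a point where some sections meet. Near $(u,b)$ the curves form a family of maps from $\PP^1$, with a coordinate $t$. There $\Phi=\Delta^{10}\prod(t_i-t_j)^{-2}$ up to a constant, where $\Delta$ is the determinant with rows
$$(1,\ t_i,\ t_i^2,\ \partial_1t_i,\ \dots,\ \partial_8t_i),\qquad i\in J .$$
Before the base change, the preimage of $H$ in this family is smooth by Bertini's theorem, so it is identified with $\Gg\times\widetilde\Theta$. Hence $t$ and the $\partial_at$ are holomorphic functions on $\widetilde\Theta$ near the fiber, and $t$ is a local coordinate at each ramification point of $\pi$. So the rows belonging to sections through one point are values of a single holomorphic function of $t_i$. It follows that $\Delta$ vanishes at $b$ to at least the order of $\prod(t_i-t_j)$. Thus $\Phi$ has at least $8c_J$ zeros. Since it has as many zeros as poles, (\ref{cj}) follows.

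\quad (d) Say that a node of a fiber of $S'$ has type $s$ if $H$ has degree $s\le d/2$ on one side of it. Let $\omega$ be the relative canonical class. Then
$$H^2+d\,H\cdot\omega=\sum_{\text{nodes}}s(d-s).$$
Indeed the left hand side vanishes on a $\PP^1$-bundle, and contracting an end component of degree $s$ lowers both sides by $s(d-s)$. Since $H\cdot\omega=-\sum p_i^2=2c-H^2$ and $H^2>0$, we obtain
$$c>\sum_{\text{nodes}}\frac{s(d-s)}{2d}.$$

We average (\ref{cj}) over $J$. The average of $c_J$ is $\theta c$, where $\theta:=110/(d(d-1))$. A node of type $s\le 1$ is never counted in $\nu_J$. A node of type $2$ is counted with probability $\theta$, and $4\theta\cdot 2(d-2)/(2d)\ge\theta$. A node of type $s\ge 3$ is counted with probability at most $1$, and for $19\le d\le 21$ we have
$$4\theta\cdot\frac{s(d-s)}{2d}\ge\frac{660(d-3)}{d^2(d-1)}>1 .$$
So the average of $4c_J$ exceeds the average of $\nu_J$, contradicting (\ref{cj}).
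\end{proof}

\begin{remark}\label{limit}
For $d=22$ the inequality (\ref{key}) reads $10\le\dim\Lambda\le 14$ and is no longer contradictory. The bound $d\le 21$ is also used in Lemmas \ref{gamma} and \ref{quartic} and in step (b) above.
\end{remark}

\section{Degenerate case}\label{deg}

Here no upper bound on the degree is needed. We use the result of \cite[p.~733]{msv} that all hyperplane sections of a general quintic threefold have at most rational double points.

\begin{lemma}\label{degenerate}
For each $d\ge 6$, a general quintic threefold contains no degenerate rational curve of degree $d$.
\end{lemma}

\begin{proof}
Assume the contrary. A general quintic contains no plane, so such a curve spans a hyperplane. The hyperplanes depend on $4$ parameters. Hence there is an irreducible family, of codimension at most $4$, of quintic surfaces $Y=\{F=0\}\subset\PP^3$ with at most rational double points, each containing a non-planar rational curve $C$ of degree $d$. Take $Y$ general in this family and let $A\subseteq H^0(\Oo_{\PP^3}(5))$ be the tangent space to the cone over the family at $F$.

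Let $\Jj\subseteq\Oo_{\PP^3}$ be the Jacobian ideal sheaf and let $n$ be its colength. Rational double points have no moduli, so the family is locally trivial at $Y$ and $A\subseteq H^0(\Jj(5))$. The latter space has codimension at least $\min\{n,6\}$. Therefore $n\le 4$, and $A$ has codimension at most $4-n$ in $H^0(\Jj(5))$.

Let $Y'\to Y$ be the minimal resolution and set $L:=N_{C,Y'}$. Since $K_{Y'}$ is the hyperplane class, $\deg L\le -d-2$. Vector fields on $Y$ lift to $Y'$ (\cite{bw}). So the sequence
$$0\to T_Y\to T_{\PP^3|Y}\xrightarrow{dF}\Jj\Oo_Y(5)\to 0$$
gives maps
$$H^0(\Jj(t))\to H^1(T_Y(t-5))\to H^1(L(t-5)),$$
compatible with multiplication by linear forms. Let $\Psi_t$ be the image of the composition. For $t=5$ the composition is the obstruction to deforming $C$ together with $Y'$, so it vanishes on $A$. Hence
$$\dim\Psi_5\le 4-n .$$

If a quadric $P$ is in the kernel for $t=2$, then its local lifts can be corrected to a section of $N_{C,\PP^3}(-3)$ mapping to $P_{|C}$. The bundle $N_{C,\PP^3}(-1)$ is spanned and has degree at most $2d-2$, so this section is zero and $P$ contains $C$. As $C$ lies on at most one quadric, we get
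$$\dim\Psi_2\ge 9-n .$$

Let $x$ be a general linear form, $\Gamma:=C\cap\{x=0\}$, and let $U_t$ be the kernel of multiplication by $x$ on $\Psi_t$. For $t\le 5$ we have $H^0(L(t-4))=0$, so $U_t$ is a subspace of $H^0(L(t-4)_{|\Gamma})\cong\CC^\Gamma$. A form of degree $5-t$ maps $U_t$ into $U_5$, acting coordinatewise. A general linear form embeds $U_4$ in $U_5$, so $\dim U_4\le 4-n$.

If $U_2$ or $U_3$ were non-zero, by uniform position it would contain a vector with no zero coordinate. Multiplying this vector by forms would give $\dim U_5\ge h_\Gamma(2)\ge 5$, which is false. Therefore
$$9-n\le\dim\Psi_2\le\dim\Psi_3\le\dim\Psi_4\le\dim U_4+\dim\Psi_5\le 8-2n ,$$
a contradiction.
\end{proof}

By Lemmas \ref{last} and \ref{degenerate} the family $M$ does not exist, and Theorem \ref{main} is proved.

\end{document}
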